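# The slowest mode is stablest: sharp noise stability for interacting particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Majority is Stablest theorem for finite-range spin systems that satisfy a log-Sobolev inequality uniformly in the boundary condition. The graph is any graph of bounded degree, and the noise is Glauber dynamics run for time $t$. Functions of small influence obey Borell's Gaussian bound with correlation $e^{-\lambda t}$, where $\lambda$ is the spectral gap. On large transitive systems the bound is attained by thresholding a slowest eigenfunction. The result covers the Ising model in every dimension, at every temperature above the critical one. For this model, majority is stablest in dimension one and in no higher dimension.

## 1. Introduction

Two central theorems describe functions of independent variables in which every variable has small influence.

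- Talagrand's inequality [T] shows that such a Boolean function has large total influence relative to its variance.
- The Majority is Stablest theorem of Mossel, O'Donnell and Oleszkiewicz [MOO] gives the exact maximum of its noise stability. The maximum is Borell's Gaussian bound [Bo].

**Previous results.** The first theorem is known for dependent variables. Völlering [V] proved it for finite-range particle systems with a log-Sobolev inequality, and Koehler, Lifshitz, Minzer and Mossel [KLMM] for such systems on bounded-degree graphs. Chen, Chen and Zhang [CCZ] removed the degree bound under Dobrushin-type or curvature conditions, and added the local Bobkov and Eldan–Gross inequalities. These influence inequalities hold up to model-dependent constants, and they do not determine the maximal stability.

The second theorem is known for correlated product spaces [M], and for algebraically structured spaces such as the slice [FKMW] and Reed–Muller codes [BGHMRS]. In a 2013 talk, Mossel and Neeman [MN] announced an extension to certain dependent variables, including Ising models. I know of no written version, and the abstract states neither the hypotheses nor the constant.

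This paper determines the maximal stability exactly for large symmetric systems, throughout the uniform log-Sobolev regime. To my knowledge it was not known even for the two-dimensional Ising model at any nonzero coupling.

### Setting

Take a finite graph with vertex set $V$, degrees at most $\Delta$ (where $\Delta\ge1$), distance $d(\cdot,\cdot)$ and balls $B(i,r)$. Let $\mu$ be a probability measure of full support on $\Omega=(\mathbb Z/q\mathbb Z)^V$. Write $E$ for its expectation and $\|\cdot\|$ for the $L^2(\mu)$ norm.

For $A\subset V$, the symbols $E_A,\operatorname{Var}_A,\operatorname{Ent}_A$ refer to $\mu$ conditioned on the spins outside $A$. Put
$$\nabla_if=f-E_{\{i\}}f,\qquad \operatorname{Inf}_i(f)=\|\nabla_if\|^2 .$$

A *move* $\alpha=(i,s)$, with $s\ne0$, adds $s$ to the spin at the site $i=i(\alpha)$. Distances between moves are distances between their sites. The operators $D_\alpha f(x)=f(x+\alpha)-f(x)$ commute. The dynamics is
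$$Lf=\sum_\alpha c_\alpha D_\alpha f,\qquad P_t=e^{tL}.$$

A *system with parameters* $(q,\Delta,b,\kappa)$ is a pair $(\mu,L)$ satisfying the following.

**(A1)** The rate $c_\alpha(x)$ lies in $[1/b,b]$ and depends only on the spins in $B(i(\alpha),1)$. Moreover $\mu(x)c_\alpha(x)=\mu(x+\alpha)c_{-\alpha}(x+\alpha)$.

**(A2)** For all $A\subset V$, all boundary conditions and all $f$,
$$\operatorname{Ent}_A(f^2)\le\kappa\sum_{i\in A}E_A(\nabla_if)^2 .$$

Condition (A1) covers heat-bath and Metropolis dynamics for bounded finite-range interactions. Condition (A2) is the classical uniform log-Sobolev inequality. For pair interactions it is equivalent, given (A1), to spectral independence [CLV, AJKPV].

Let $\lambda$ be the spectral gap of $L$, and let $(X_t)$ be the stationary process. Let $\Phi$ be the standard normal distribution function. For standard Gaussians $G,G'$ with correlation $\rho$, put
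$$\Lambda_\rho(a,a')=\mathbb P\big(G\le\Phi^{-1}(a),\ G'\le\Phi^{-1}(a')\big).$$

### Results

**Theorem 1.** For every $\varepsilon>0$ there is $\tau=\tau(\varepsilon,q,\Delta,b,\kappa)>0$ with the following property. In any system with these parameters, let $f,\tilde f:\Omega\to[0,1]$, with $\max_i\operatorname{Inf}_i(f)\le\tau$. Then for all $t\ge0$,
$$\mathbb E\big[f(X_0)\tilde f(X_t)\big]\le\Lambda_{e^{-\lambda t}}(Ef,E\tilde f)+\varepsilon .$$

The main term involves only the gap of the unconditioned system. The other parameters affect only $\tau$. No monotonicity, amenability or smallness of the interaction is assumed.

A *symmetry* is a permutation of $V$ whose action on functions commutes with $L$. A sequence of functions has *vanishing influences* if $\max_i\operatorname{Inf}_i\to0$.

**Theorem 2 (sharpness).** Consider a sequence of systems with fixed parameters, in which the size of the smallest orbit of the symmetry group tends to infinity. There are eigenfunctions $-L\psi=\lambda\psi$ with the following property. For $a\in(0,1)$, the functions $f_a=1\{\psi\le\Phi^{-1}(a)\}$ have vanishing influences and $Ef_a\to a$. For $a,a'\in(0,1)$ and $t>0$,
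$$\mathbb E[f_a(X_0)f_{a'}(X_t)]-\Lambda_{e^{-\lambda t}}(a,a')\to0 .$$

**Theorem 3 (Ising model).** Consider heat-bath dynamics for the zero-field Ising model on $(\mathbb Z/N\mathbb Z)^d$, with coupling $0<J<J_c(d)$, where $J_c(1)=\infty$. Fix $t>0$ and let $N\to\infty$ through odd integers. Boolean functions with mean tending to $1/2$ and vanishing influences satisfy
$$\mathbb P\big(f(X_0)\ne f(X_t)\big)\ge\tfrac1\pi\arccos(e^{-\lambda t})-o(1).$$
Some increasing, translation-invariant function attains this bound. Majority attains it if $d=1$. If $d\ge2$, majority exceeds it by at least a constant $c(d,J,t)>0$ for all large $N$.

For comparison, the spectral gap alone gives the lower bound $(1-e^{-\lambda t})/2$. That is of order $t$ for small $t$, while the true answer is of order $\sqrt t$.

The proof uses compactness and gives no explicit value of $\tau$. Also, (A2) is stronger than the log-Sobolev inequality for $\mu$ alone, which is what [V] and [KLMM] assume.

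### Method

There is no product basis in which to run the invariance principle. The Bakry–Émery curvature can also be much smaller than $\lambda$. The main step, Theorem 8, shows that *on functions of small influence the curvature is at least the spectral gap*.

To prove it, we evaluate each partial derivative at a configuration whose distant spins come from an independent sample. The resulting vector field is almost curl-free. A dimension-free Hodge inequality shows that it is close to a gradient, and the spectral gap applies to that gradient.

Several ingredients adapt known ideas:

- The Hodge inequality combines a local-to-global step in the spirit of Garland [G] with the reduction to small components used in [CLV].
- Applying the log-Sobolev inequality to derivatives follows [FS].
- The gradient bound in Section 5 is an asymptotic form of one of Bakry and Ledoux [BL].
- The final comparison is a semigroup analogue of Eldan's proof of Borell's theorem [E].

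## 2. Preliminaries

Constants $C$ depend only on $(q,\Delta,b,\kappa)$ unless stated otherwise. Sequences of systems have fixed parameters, and their index $n$ is suppressed.

By (A1), the ratio $\mu(x+\alpha)/\mu(x)$ lies in $[b^{-2},b^2]$ and depends only on the spins in $B(i(\alpha),1)$. We use the following consequences freely.

- For $\alpha$ at $i$, we have $D_\alpha\nabla_i=D_\alpha$ and $\|D_\alpha f\|\le C\|\nabla_if\|$. Pointwise, $(\nabla_if)^2\le\sum_{\alpha\text{ at }i}(D_\alpha f)^2$.
- If $d(i,A)\ge2$, then $E_A$ commutes with $\nabla_i$ and with $D_\alpha$ for $\alpha$ at $i$. Hence, for $d(i,j)\ge2$,
$$\|\nabla_i\nabla_jf\|^2\le\sum_{\alpha\text{ at }i,\ \beta\text{ at }j}\|D_\alpha D_\beta f\|^2 .$$
- Let $\max_Kw(x)$ be the maximum of $w$ over configurations equal to $x$ off $K$. For $w\ge0$, we have $E\max_Kw\le(qb^2)^{|K|}Ew$.

Linearizing (A2) gives the conditional Poincaré inequality
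$$\operatorname{Var}_Af\le\kappa\sum_{i\in A}E_A(\nabla_if)^2. \tag{1}$$
Thus $\lambda\ge1/C$. Testing with a function of one spin gives $\lambda\le C$.

Define
$$\Gamma(f,g)=\tfrac12\sum_\alpha c_\alpha D_\alpha f\,D_\alpha g,\qquad \Gamma(g)=\Gamma(g,g),\qquad \mathcal E=E\Gamma,$$
$$\Gamma_2(g)=\tfrac12L\Gamma(g)-\Gamma(g,Lg).$$
By reversibility and the spectral theorem,
$$E\Gamma_2(g)=\|Lg\|^2\ge\lambda\,\mathcal E(g). \tag{2}$$

### Fields

A *field* is a family of functions $h=(h_i)_{i\in V}$ with $\nabla_ih_i=h_i$. An example is $\nabla g=(\nabla_ig)_i$. For a field, put
$$\omega_\alpha=D_\alpha h_{i(\alpha)},\qquad H_{\alpha\beta}=D_\beta\omega_\alpha,\qquad \Gamma(h)=\tfrac12\sum_\alpha c_\alpha\omega_\alpha^2,$$
$$\|h\|_*^2=\sum_i\|h_i\|^2+\sum_{i,\beta}\|D_\beta h_i\|^2 .$$
With $c_\alpha^\beta=c_\alpha(\cdot+\beta)$, let $Q(h)=\sum_{\alpha,\beta}Q_{\alpha\beta}(h)$, where
$$Q_{\alpha\beta}=\tfrac14c_\beta c_\alpha^\beta H_{\alpha\beta}^2+\tfrac14c_\beta(D_\beta c_\alpha)\omega_\alpha^2+\tfrac12(c_\beta c_\alpha^\beta-c_\alpha c_\beta^\alpha)\omega_\alpha H_{\alpha\beta}-\tfrac12c_\alpha(D_\alpha c_\beta)\omega_\alpha\omega_\beta .$$

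For $h=\nabla g$ we have $\omega_\alpha=D_\alpha g$, and
$$D_\beta(c_\alpha\omega_\alpha^2)=(D_\beta c_\alpha)\omega_\alpha^2+2c_\alpha^\beta\omega_\alpha H_{\alpha\beta}+c_\alpha^\beta H_{\alpha\beta}^2,$$
$$D_\alpha Lg=\sum_\beta\big[(D_\alpha c_\beta)\omega_\beta+c_\beta^\alpha H_{\alpha\beta}\big].$$
These identities give $Q(\nabla g)=\Gamma_2(g)$.

For any field,
$$Q_{\alpha\beta}=\tfrac14c_\alpha c_\beta H_{\alpha\beta}^2\quad\text{when }d(\alpha,\beta)\ge2. \tag{3}$$
For the remaining pairs, $Q_{\alpha\beta}\ge H_{\alpha\beta}^2/C-C(\omega_\alpha^2+\omega_\beta^2)$. Hence, pointwise,
$$\Gamma_2(g)\ge C^{-1}\sum_{\alpha,\beta}(D_\alpha D_\beta g)^2-C\,\Gamma(g). \tag{4}$$
Also $E|Q(h)|+E\Gamma(h)\le C\|h\|_*^2$ for every field.

**Lemma 4.**

(a) For any $g$ and $\delta>0$, put $m=\sqrt{\delta^2+\Gamma(g)}$. Each of the following is at most $C\|Lg\|^2$:
$$\sum_{\alpha,\beta}\|D_\alpha D_\beta g\|^2,\quad \|\nabla g\|_*^2,\quad E|\Gamma_2(g)|,\quad \sum_\alpha\operatorname{Ent}\big((D_\alpha g)^2\big),\quad \mathcal E(m).$$

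(b) If $0\le f\le1$, then $\|LP_tf\|\le1/t$, and $\Gamma(P_tf)\le C/\min(t,1)$ pointwise.

(c) Let $\mathsf N_{\alpha\beta}=1\{d(\alpha,\beta)\le1\}$. For $1\le p\le\infty$,
$$\|D_\alpha P_tf\|_p\le\sum_\beta(e^{Ct\mathsf N})_{\alpha\beta}\|D_\beta f\|_p .$$
Moreover $\sum_{\alpha:\,d(\alpha,\beta)\ge k}(e^{Ct\mathsf N})_{\alpha\beta}\le\sum_{j\ge k}(C't)^j/j!$.

*Proof.* (a) The first bound follows from (2) and (4). It implies the next two, and with (A2) it implies the fourth. The function $m$ is the Euclidean norm of the vector $(\delta,(\sqrt{c_\alpha/2}\,\omega_\alpha)_\alpha)$. So
$$(D_\beta m)^2\le C\sum_\alpha H_{\alpha\beta}^2+C\sum_{\alpha:\,d(\alpha,\beta)\le1}\omega_\alpha^2,$$
which gives the last bound.

(b) The first bound is spectral. By (4), $e^{2Cs}P_s\Gamma(P_{t-s}f)$ is nondecreasing in $s$. Therefore
$$1\ge P_tf^2-(P_tf)^2=2\int_0^tP_s\Gamma(P_{t-s}f)\,ds\ge2\Gamma(P_tf)\int_0^te^{-2Cs}ds .$$

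(c) The functions $\omega_\alpha=D_\alpha P_tf$ solve
$$(\partial_t-L)\omega_\alpha=\sum_{\beta:\,d(\alpha,\beta)\le1}(D_\alpha c_\beta)\,\omega_\beta(\cdot+\alpha).$$
Apply Duhamel's formula, take $L^p$ norms, and iterate. The tail bound holds because $\mathsf N$ is symmetric with bounded row sums, and $(\mathsf N^j)_{\alpha\beta}=0$ for $j<d(\alpha,\beta)$. ∎

Call a sequence $g$ **diffuse** if it has vanishing influences and $\|Lg\|$ is bounded. If $g$ is diffuse, so is $P_tg$. If $0\le f\le1$ has vanishing influences, then Lemma 4 shows that $P_tf$ is diffuse for every $t>0$.

**Lemma 5.** If the functions $0\le\theta_\alpha\le1$ satisfy $E\theta_\alpha\le\eta<1$, then
$$\sum_\alpha E\big[\theta_\alpha(D_\alpha g)^2\big]\le\frac{C\|Lg\|^2}{\log(1/\eta)} .$$

*Proof.* Take $s=\log(1/\eta)$, so that $Ee^{s\theta_\alpha}\le2$. The entropy inequality gives $sE[\theta_\alpha w]\le\operatorname{Ent}w+(\log2)Ew$ for $w\ge0$. Put $w=(D_\alpha g)^2$, sum over $\alpha$, and use Lemma 4(a). ∎

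Choosing $\theta_\alpha=\min(1,|D_\alpha g|)$ shows that diffuse sequences satisfy
$$\sum_\alpha E\big[(D_\alpha g)^2\min(1,|D_\alpha g|)\big]\to0. \tag{5}$$
Suppose $F''$ and $F'''$ are uniformly bounded on an interval containing the range of $g$. Taylor's formula then gives the asymptotic chain rule
$$E\big|LF(g)-F'(g)Lg-F''(g)\Gamma(g)\big|\to0. \tag{6}$$
The left side is also at most $C_F\,\mathcal E(g)$. This lets us integrate (6) in time by dominated convergence.

**Lemma 6.** Fix $r$. Let $0\le u\le1$ depend only on the spins in $B(i,r)$. Then $\|E_{B(i,R)}u-Eu\|\to0$ as $R\to\infty$, uniformly in the system, in $i$ and in $u$.

*Proof.* Put $w=E_{B(i,R)}u-Eu$. For every $t$,
$$\|w\|^2=E[uw]=E[wP_tu]+\int_0^t\mathcal E(P_su,w)\,ds .$$
The first term is at most $e^{-\lambda t}$. We have $|D_\alpha w|\le1$, and $D_\alpha w=0$ for moves in $B(i,R)$. By Lemma 4(c), the integral tends to zero uniformly as $R\to\infty$ with $t$ fixed. Now let $t\to\infty$. ∎

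## 3. A dimension-free Hodge inequality

For a field $h$, define
$$U_{ij}=\sum_{\alpha\text{ at }i,\ \beta\text{ at }j}\|D_\alpha D_\beta(h_i-h_j)\|^2,\qquad \operatorname{curl}(h)^2=\sum_{i,j}U_{ij}.$$
Subtracting a gradient from $h$ does not change $U_{ij}$. Also $\operatorname{curl}(h)\le C\|h\|_*$.

**Proposition 7.** For every field $h$ there is a function $u$ with $\|h-\nabla u\|_*\le C\operatorname{curl}(h)$. Consequently,
$$E\big[Q(h)-\lambda\Gamma(h)\big]\ge-C\operatorname{curl}(h)\,\|h\|_*. \tag{7}$$

*Proof.* The quadratic form in (7) is bounded with respect to $\|\cdot\|_*$, and it is nonnegative on gradients by (2). So (7) follows from the first assertion.

For $A\subset V$ put
$$Z_A=\min_u\sum_{i\in A}\|h_i-\nabla_iu\|^2 .$$
This too is unchanged by subtracting a gradient from $h$. If $u$ is a minimizer, the field $h^A=h-\nabla u$ satisfies
$$\sum_{i\in A}h^A_i=0,\qquad \sum_{i\in A}\|h^A_i\|^2=Z_A .$$

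We need two inequalities that hold for every field. The first is
$$Z_A\ge\sum_{i\in A}\|h_i\|^2-\kappa\Big\|\sum_{i\in A}h_i\Big\|^2. \tag{8}$$
To see it, expand the square in the definition of $Z_A$. The cross term is $-2\langle\sum_Ah_i,\,u-E_Au\rangle$, and (1) gives $\sum_A\|\nabla_iu\|^2\ge\|u-E_Au\|^2/\kappa$.

For the second, let $d(i,j)\ge2$. The orthogonal projections $\nabla_i,\nabla_j$ commute. So $\langle h_i,h_j\rangle=\langle\nabla_jh_i,\nabla_ih_j\rangle$ and $\nabla_jh_i-\nabla_ih_j=\nabla_i\nabla_j(h_i-h_j)$. Hence
$$2\langle h_i,h_j\rangle\ge\|\nabla_jh_i\|^2+\|\nabla_ih_j\|^2-U_{ij}. \tag{9}$$

*Step 1: small sets.* Label a set $K$ as $\{1,\dots,k\}$. Let $T_j$ be the operator that evaluates a function with spin $j$ set to $0$. Put
$$u=\sum_{j=1}^kT_{j+1}\cdots T_k(1-T_j)h_j .$$
Since $\sum_jT_{j+1}\cdots T_k(1-T_j)=1-T_1\cdots T_k$, for $i\in K$ we have
$$(1-T_i)(u-h_i)=\sum_{j\ne i}T_{j+1}\cdots T_k(1-T_i)(1-T_j)(h_j-h_i).$$
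The $j$th term has squared norm at most $(qb^2)^kU_{ij}$. Also $\|\nabla_iv\|\le\|(1-T_i)v\|$ for every $v$. Thus
$$Z_K\le(2qb^2)^{|K|}\sum_{i,j\in K}U_{ij}. \tag{10}$$

*Step 2: sparse random sets.* Let $S\subset V$, and let $K$ range over its connected components. Expand $\|\sum_{i\in S}h_i^S\|^2=0$, and apply (9) to pairs in different components. This gives
$$\sum_K\Big\|\sum_{i\in K}h_i^S\Big\|^2\le\operatorname{curl}(h)^2 .$$
Applying (8) to $h^S$ on each $K$, we get
$$Z_S\le\sum_KZ_K+\kappa\operatorname{curl}(h)^2 .$$

Now let $S$ contain each site independently with probability $p$, and let $F(p)$ be the mean of $Z_S$. At most $\Delta^{2k}$ connected sets of size $k$ contain a given site. So for $p_0=(4qb^2\Delta^2)^{-1}$, (10) gives
$$F(p_0)\le\Big(\sum_{k\ge1}2^{-k}+\kappa\Big)\operatorname{curl}(h)^2=(1+\kappa)\operatorname{curl}(h)^2 .$$

*Step 3: from sparse sets to $V$.* For $j\in S$, apply (8) to $h^S$ on $S\setminus\{j\}$:
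$$Z_{S\setminus\{j\}}\ge Z_S-(1+\kappa)\|h_j^S\|^2 .$$
Summing over $j$ and using Russo's formula,
$$pF'(p)=\mathbb E\sum_{j\in S}\big(Z_S-Z_{S\setminus\{j\}}\big)\le(1+\kappa)F(p).$$
Therefore $Z_V=F(1)\le p_0^{-1-\kappa}F(p_0)\le C\operatorname{curl}(h)^2$.

*Step 4: derivatives.* Expand $\|\sum_ih_i^V\|^2=0$. Use Cauchy–Schwarz for adjacent pairs and (9) for pairs at distance at least 2. This yields
$$\sum_{d(i,j)\ge2}\|\nabla_jh^V_i\|^2\le\Delta Z_V+\operatorname{curl}(h)^2 .$$
The corresponding sum over $d(i,j)\le1$ is at most $(\Delta+1)Z_V$. Hence $\|h^V\|_*\le C\operatorname{curl}(h)$. ∎

## 4. Curvature on diffuse functions

**Theorem 8.** Let $g$ be diffuse, fix $\delta>0$, and put $m=\sqrt{\delta^2+\Gamma(g)}$. For every sequence $\varphi:\Omega\to[0,1]$ with $\mathcal E(\varphi)$ bounded,
$$\liminf_{n\to\infty}E\Big[\varphi\,\big(\Gamma_2(g)-\Gamma(m)-\lambda\Gamma(g)\big)\Big]\ge0 .$$

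This is an asymptotic form of the reinforced Bakry–Émery condition used in [CCZ], with the constant equal to $\lambda$.

*Proof.* In this proof, constants may also depend on the bounds for $\|Lg\|$ and $\mathcal E(\varphi)$.

It suffices to prove the claim along a subsequence of any given subsequence. So we may assume that
$$a_k=\lim_n\sum_{d(\alpha,\beta)=k}\|D_\alpha D_\beta g\|^2$$
exists for every finite $k$. By Lemma 4(a), $\sum_ka_k<\infty$. Hence $\epsilon(\ell):=\sum_{k>\ell}a_k\to0$ as $\ell\to\infty$. Second derivatives at distances that diverge with $n$ need not be small, and $\epsilon(\ell)$ does not count them.

Fix $2\le\ell<r$ and $R>r+2\ell$. In Steps 1–3, $\mathsf o$ denotes a quantity such that, for each fixed $\ell$,
$$\limsup_{r\to\infty}\ \limsup_{R\to\infty}\ \limsup_{n\to\infty}|\mathsf o|=0 .$$
Split $Q=Q^{\le\ell}+Q^{>\ell}$ according to the value of $d(\alpha,\beta)$.

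**Step 1: averaging over an annulus.** Put
$$A_i=B(i,R)\setminus B(i,r),\qquad \bar h_i=E_{A_i}\nabla_ig .$$
Then $\bar h$ is a field. By (1),
$$\sum_i\|\nabla_ig-\bar h_i\|^2\le\kappa\sum_{r<d(\alpha,\beta)\le R}\|D_\alpha D_\beta g\|^2=\mathsf o. \tag{11}$$
We claim also that
$$\sum_{\ell<d(i,\beta)\le r}\|D_\beta\bar h_i\|^2\le C\epsilon(\ell)+\mathsf o. \tag{12}$$

To prove this, take any $A\subset V$, any function $v$, and a move $\beta$ outside $A$. Let $\chi_\beta$ be the ratio $\mu(\cdot+\beta)/\mu$, divided by its $E_A$-expectation. Then $0\le\chi_\beta\le b^4$, and
$$D_\beta E_Av=E_A[\chi_\beta D_\beta v]+\operatorname{Cov}_A(\chi_\beta,v).$$
Within $A$, the function $\chi_\beta$ depends only on spins adjacent to $\beta$. So (1) gives $\operatorname{Var}_A(\sum_\beta s_\beta\chi_\beta)\le C\sum_\beta s_\beta^2$ for all real numbers $s_\beta$. By duality,
$$\sum_\beta\operatorname{Cov}_A(\chi_\beta,v)^2\le C\operatorname{Var}_Av .$$
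Now take $A=A_i$ and $v=\nabla_ig$, and sum over $i$. The covariance terms are controlled by (11). The other terms contribute at most $C\sum_{\ell<d(\alpha,\beta)\le r}\|D_\alpha D_\beta g\|^2$. This proves (12).

**Step 2: a transfer principle.** Let $x,y$ be independent samples from $\mu$. Put $B_i=B(i,r+\ell)$ and $B_i'=B(i,R-\ell)$. Let $z^i$ be the configuration equal to $x$ on $B_i$ and to $y$ elsewhere.

Suppose that $w_i$ does not depend on the spins in $B_i'\setminus B_i$, and that
$$|w_i|\le\bar w_i:=C_{\ell,r}\sum_{j\in B(i,\ell)}\max\nolimits_{B_i}\bar h_j^2 .$$
We claim that
$$\sum_i\Big|E_{x,y}\big[\varphi(y)w_i(z^i)\big]-E[\varphi w_i]\Big|=\mathsf o. \tag{13}$$

For $j\in B(i,\ell)$ we have $B_i'\setminus B_i\subset A_j$. Hence $\bar w_i$ depends only on the spins outside $B_i'$. In both expectations in (13), replace $\varphi$ by $E_{B_i'}\varphi$, and then condition on the spins outside $B_i'$. This shows that the $i$th term is at most $4E[\bar w_i\theta_i]$, where
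$$4\theta_i=2E_{B_i'}\big|\varphi-E_{B_i'}\varphi\big|+\sum_\xi\big|E_{B_i'}1_\xi-E1_\xi\big| .$$
Here $\xi$ ranges over configurations on $B_i$, and $1_\xi$ is the corresponding indicator.

We have $0\le\theta_i\le1$, and $\theta_i$ does not depend on the spins in $B_i$. So we may remove the maximum over $B_i$ at the cost of a factor $C_{\ell,r}$. Jensen's inequality for $\bar h_j^2$ then gives
$$E[\bar w_i\theta_i]\le C_{\ell,r}\sum_{j\in B(i,\ell)}\ \sum_{\alpha\text{ at }j}E\big[(E_{A_j}\theta_i)(D_\alpha g)^2\big]. \tag{14}$$
The constant here does not depend on $R$.

Fix $\eta\in(0,1)$. By Lemma 6, the sum over $\xi$ has mean at most $\eta$ once $R$ is large. By (1),
$$\sum_i\|\varphi-E_{B_i'}\varphi\|^2\le C_R .$$
Thus $E\theta_i\le\eta$ for all but at most $C_R/\eta^2$ sites $i$.

The exceptional sites contribute to the sum of (14) an amount tending to zero as $n\to\infty$, because $g$ has vanishing influences. The other sites contribute at most $C_{\ell,r}/\log(1/\eta)$ by Lemma 5, since each $\alpha$ occurs with at most $C_\ell$ sites $i$. As $\eta$ is arbitrary, (13) follows.

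**Step 3: splicing.** For fixed $y$, define
$$h_i^y(x)=\bar h_i\big(x\text{ on }B(i,r),\ y\text{ elsewhere}\big).$$
This is a field in the variable $x$, because the conditional law at $i$ depends only on the neighbours of $i$. For $j\in B(i,\ell)$ we have $h_j^y(x)=\bar h_j(z^i)$.

Call $W=\sum_iW_i$ a *local form* if it has the following two properties:

- $W_i(h)(x)$ is a quadratic form in the numbers $h_j(x')$, where $j\in B(i,\ell)$ and $x'=x$ off $B(i,\ell)$.
- Its coefficients are bounded by $C_\ell$ and depend only on the spins of $x$ in $B(i,\ell+1)$.

For such a form, $W_i(h^y)(x)=W_i(\bar h)(z^i)$, and $w_i=W_i(\bar h)$ meets the hypotheses of Step 2. Moreover $E|W(\bar h)-W(\nabla g)|=\mathsf o$, by (11) and Cauchy–Schwarz. Therefore
$$E_y\big[\varphi(y)\,E_xW(h^y)\big]=E\big[\varphi\,W(\nabla g)\big]+\mathsf o. \tag{15}$$
Both (13) and (15) also hold with $1$ in place of $\varphi$.

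The nonlocal terms are controlled by
$$T(h)=\sum_{d(i,\beta)>\ell}\|D_\beta h_i\|^2 .$$
Note that $D_\beta h_i^y=0$ when $d(i,\beta)>r$. Apply (13), with weight $1$, to $w_i=\sum_{\beta:\,\ell<d(i,\beta)\le r}(D_\beta\bar h_i)^2$. Together with (12), this gives
$$E_yT(h^y)\le C\epsilon(\ell)+\mathsf o. \tag{16}$$

In each of $\|h\|_*^2$ and $\operatorname{curl}(h)^2$, the terms at distance at most $\ell$ make up the mean of a local form. The remaining terms are at most $CT(h)$. The local form for the curl vanishes on $\nabla g$. So (15) and (16) give
$$E_y\|h^y\|_*^2\le C+\mathsf o,\qquad E_y\operatorname{curl}(h^y)^2\le C\epsilon(\ell)+\mathsf o,$$
with $C$ independent of $\ell$.

Finally, $Q^{\le\ell}-\lambda\Gamma$ is a local form, and $EQ^{>\ell}(h)\le CT(h)$. Apply (15), then apply (7) to each field $h^y$, using $0\le\varphi\le1$:
$$E\big[\varphi\,(Q^{\le\ell}-\lambda\Gamma)(\nabla g)\big]\ge-CE_y\big[\operatorname{curl}(h^y)\|h^y\|_*+T(h^y)\big]+\mathsf o .$$
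The left side does not depend on $r$ or $R$. By Cauchy–Schwarz,
$$\liminf_nE\big[\varphi\,(Q^{\le\ell}(\nabla g)-\lambda\Gamma(g))\big]\ge-C\sqrt{\epsilon(\ell)}. \tag{17}$$

**Step 4: the distant pairs dominate $\Gamma(m)$.** Put
$$S_\beta=\tfrac12\sum_{\alpha:\,d(\alpha,\beta)\le\ell}c_\alpha(D_\alpha g)^2,\qquad m_\beta=\sqrt{m^2-S_\beta}.$$
The move $\beta$ does not change the rates that appear in $m_\beta$. The triangle inequality and (3) therefore give
$$\tfrac12\sum_\beta c_\beta(D_\beta m_\beta)^2\le Q^{>\ell}(\nabla g).$$
Also $(m-m_\beta)^2\le\min(S_\beta,S_\beta^2/\delta^2)$. By (5),
$$\sum_\beta\|D_\beta(m-m_\beta)\|^2\le C\sum_\beta\|m-m_\beta\|^2\to0 .$$
Since $EQ^{>\ell}(\nabla g)$ is bounded, it follows that
$$\liminf_nE\big[\varphi\,(Q^{>\ell}(\nabla g)-\Gamma(m))\big]\ge0 .$$
Add this to (17) and let $\ell\to\infty$. ∎

## 5. Proof of Theorem 1

Put
$$I=\Phi'\circ\Phi^{-1},\qquad \sigma(t)=\sqrt{(e^{2\lambda t}-1)/\lambda}.$$
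Then $I\,I''=-1$ and $\sigma'=1/\sigma+\lambda\sigma$.

**Proposition 9.** Fix $\eta\in(0,1/2)$. Let $f:\Omega\to[\eta,1-\eta]$ have vanishing influences, and put $g_t=P_tf$. For every $t>0$,
$$E\Big(\Gamma(g_t)-\frac{I(g_t)^2}{\sigma(t)^2}\Big)_+\to0 .$$

*Proof.* Fix $s\in(0,t)$ and $\delta\in(0,1]$. For $u>s$ put
$$\sigma_u=\sigma(u-s),\qquad m_u=\sqrt{\delta^2+\Gamma(g_u)},\qquad z_u=I(g_u)-\sigma_um_u .$$
By Lemma 4(b) there is $s'\in(s,t)$, independent of $n$ and $\delta$, with $z_{s'}\ge0$. We work on $[s',t]$. Constants $C'$ may depend on $\eta,s,t$, but not on $n$ or $\delta$.

Let $\mathcal B_u=\Gamma_2(g_u)-\Gamma(m_u)-\lambda\Gamma(g_u)$. The exact identity $L(m^2)=2mLm+2\Gamma(m)$ gives
$$(\partial_u-L)m_u=-\frac{\mathcal B_u+\lambda\Gamma(g_u)}{m_u}\le-\lambda m_u+\lambda\delta-\frac{\mathcal B_u}{m_u}.$$
By (6), there are errors $e_u$ with $\int_{s'}^tE|e_u|\,du\to0$ such that
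$$(\partial_u-L)I(g_u)=\frac{m_u^2-\delta^2}{I(g_u)}+e_u\ge\frac{2m_u}{\sigma_u}-\frac{I(g_u)}{\sigma_u^2}-C'\delta+e_u .$$
Combining these with the equation for $\sigma$,
$$(\partial_u-L+\sigma_u^{-2})z_u\ge\frac{\sigma_u\mathcal B_u}{m_u}-C'\delta+e_u. \tag{18}$$

Put
$$\xi=1\{z_t<0\},\qquad w_u=\exp\int_{s'}^u\sigma_v^{-2}dv,\qquad \varphi_u=\frac{\delta\,P_{t-u}\xi}{m_u}.$$
Differentiate $w_uE[z_uP_{t-u}\xi]$, use (18), and integrate. Since $z_{s'}\ge0$,
$$-w_t\,E(z_t)_-\ge\frac1\delta\int_{s'}^tw_u\sigma_u\,E[\varphi_u\mathcal B_u]\,du-C'\delta-o(1).$$

For each $u<t$ we have $0\le\varphi_u\le1$, and $\mathcal E(\varphi_u)$ is bounded in $n$ by Lemma 4. So Theorem 8 gives $\liminf_nE[\varphi_u\mathcal B_u]\ge0$. By Lemma 4, $E|\mathcal B_u|$ is bounded uniformly in $n$ and $u$. Fatou's lemma now yields $\limsup_nE(z_t)_-\le C'\delta$.

Since $\sqrt{\Gamma(g_t)}\le m_t$ and $\delta$ is arbitrary,
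$$E\big(\sigma(t-s)\sqrt{\Gamma(g_t)}-I(g_t)\big)_+\to0 .$$
The function $\Gamma(g_t)$ is uniformly bounded, so letting $s\to0$ finishes the proof. ∎

### A family of convex test functions

Fix $c\in(0,1)$. For $r,p\in(0,1)$ put
$$\Psi_r(p)=\max_{0\le p'\le1}\big[\Lambda_r(p,p')-cp'\big].$$
Taking $p'=0$ and $p'=1$ shows that $\Psi_r(p)\ge(p-c)_+$.

Write $x=\Phi^{-1}(p)$ and $y=\Phi^{-1}(p')$. The derivative
$$\partial_{p'}\Lambda_r=\Phi\Big(\frac{x-ry}{\sqrt{1-r^2}}\Big)$$
decreases from $1$ to $0$ as $p'$ increases. The maximum is therefore at the unique point where this derivative equals $c$. At that point,
$$v:=\frac{y-rx}{\sqrt{1-r^2}}=\frac{x\sqrt{1-r^2}-\Phi^{-1}(c)}{r}.$$
Recall that $\partial_r\Lambda_r$ is the bivariate Gaussian density at $(x,y)$. Differentiating at the maximizer gives
$$\Psi_r'=\Phi(v),\qquad \Psi_r''=\frac{\sqrt{1-r^2}\,\Phi'(v)}{r\,\Phi'(x)},\qquad \partial_r\Psi_r=\frac{\Phi'(x)\Phi'(v)}{\sqrt{1-r^2}} .$$
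So $\Psi_r$ is smooth, convex, 1-Lipschitz and increasing in $r$. It satisfies
$$\partial_r\Psi_r=\frac r{1-r^2}\,I^2\,\Psi_r''. \tag{19}$$

### Conclusion of the proof

Suppose Theorem 1 fails for some $\varepsilon$. Then there is a sequence of counterexamples in which $f$ has vanishing influences. Pass to a subsequence along which $\lambda$ converges, $t_n\to t\in[0,\infty]$, $Ef\to a$ and $E\tilde f\to a'$.

The function $\Lambda$ is jointly continuous. If $t=0$, or if one of $a,a'$ is $0$ or $1$, its limiting value is $\min(a,a')$, which is a trivial upper bound. If $t=\infty$, both sides tend to $aa'$. So these cases cannot occur.

We may now replace $t_n$ by $t$, by Lemma 4(b). We may also replace $f$ by $\eta+(1-2\eta)f$ for a small fixed $\eta$, updating $a$. The inequality is still violated by $\varepsilon/2$.

Put $\rho=e^{-\lambda t}$ and $\rho_*=\lim\rho$, and choose $c=\partial_{a'}\Lambda_{\rho_*}(a,a')$. Then
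$$ca'+\Psi_{\rho_*}(a)=\Lambda_{\rho_*}(a,a'). \tag{20}$$
For $u>t$ define $r(u)\in(0,\rho)$ by
$$1-r(u)^2=\frac{1-\rho^2}{1-e^{-2\lambda u}} .$$
Differentiation gives $rr'/(1-r^2)=\sigma(u)^{-2}$.

Fix $t<t'<T$. On $[t',T]$, the values $r(u)$ stay in a compact subset of $(0,1)$. By (19), (6) and $EL\Psi_r(g_u)=0$,
$$\frac d{du}E\Psi_{r(u)}(g_u)=E\Big[\Psi''_{r(u)}(g_u)\Big(\frac{I(g_u)^2}{\sigma(u)^2}-\Gamma(g_u)\Big)\Big]+o(1).$$
Proposition 9 and dominated convergence give
$$E(g_{t'}-c)_+\le E\Psi_{r(t')}(g_{t'})\le E\Psi_{r(T)}(g_T)+o(1)\le\Psi_\rho(Ef)+e^{-\lambda T}+o(1).$$
Also $\|g_t-g_{t'}\|\le(t'-t)/t$. Letting $n\to\infty$, and then $t'\downarrow t$ and $T\to\infty$, we obtain
$$\limsup_nE(g_t-c)_+\le\Psi_{\rho_*}(a).$$

Finally, by reversibility,
$$\mathbb E[f(X_0)\tilde f(X_t)]=E[\tilde fg_t]\le cE\tilde f+E(g_t-c)_+ .$$
By (20), the upper limit of this is at most $\Lambda_{\rho_*}(a,a')$. This is a contradiction. ∎

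## 6. Sharpness and the Ising model

Call a diffuse sequence $\psi$ of mean zero *flat* if, for every $u\ge0$,
$$E\big|\Gamma(P_u\psi)-\mathcal E(P_u\psi)\big|\to0 .$$

**Lemma 10.** Fix $t>0$. Suppose $\|\psi\|=1$, and every linear combination of $\psi$ and $P_t\psi$ with fixed coefficients is flat. Then the functions $f_a=1\{\psi\le\Phi^{-1}(a)\}$ have vanishing influences and $Ef_a\to a$. Moreover
$$\mathbb E[f_a(X_0)f_{a'}(X_t)]-\Lambda_{\langle\psi,P_t\psi\rangle}(a,a')\to0 .$$

*Proof.* Let $g$ be flat, and put
$$F_u=\exp\big(\mathrm iP_ug-\tfrac12\|g\|^2+\tfrac12\|P_ug\|^2\big).$$
By (6), $(\partial_u-L)F_u$ equals $(\Gamma(P_ug)-\mathcal E(P_ug))F_u$ up to an error that vanishes in $L^1$. Flatness and Duhamel's formula give $P_ue^{\mathrm ig}-F_u\to0$ in $L^1$ for each $u$. Taking expectations, and then $u$ large, gives $Ee^{\mathrm ig}-e^{-\|g\|^2/2}\to0$.

Apply the first conclusion to $v\psi$ at time $t$, and the second to $v'\psi+vP_t\psi$. This gives
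$$\mathbb E\,e^{\mathrm iv'\psi(X_0)+\mathrm iv\psi(X_t)}-\exp\Big(-\tfrac12\big(v^2+v'^2+2vv'\langle\psi,P_t\psi\rangle\big)\Big)\to0 .$$
So the pair has the corresponding Gaussian limit along every subsequence on which $\langle\psi,P_t\psi\rangle$ converges. This proves the claims about means and correlations.

For the influences, note that for every $\eta>0$,
$$\|D_\alpha f_a\|^2\le\mu\big(|\psi-\Phi^{-1}(a)|\le\eta\big)+\eta^{-2}\|D_\alpha\psi\|^2 .$$
Let $n\to\infty$ and then $\eta\to0$. ∎

### Proof of Theorem 2

Let $k$ be the dimension of the $\lambda$-eigenspace, and let $s$ be the smallest orbit size. Let $\psi$ be a standard Gaussian vector in that eigenspace.

We have $\sum_i\operatorname{Inf}_i(\psi)\le C\|\psi\|^2$. The mean of $\operatorname{Inf}_i(\psi)$ is constant on orbits, so it is at most $Ck/s$. The second moment of a nonnegative Gaussian quadratic form is at most three times its squared mean. Hence $\sum_i\operatorname{Inf}_i(\psi)^2$ has mean at most $Ck^2/s$, whereas $\|\psi\|^4$ has mean at least $k^2$.

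So some eigenfunction with $\|\psi\|=1$ satisfies $\sum_i\operatorname{Inf}_i(\psi)^2\le C/s$. This sequence is diffuse.

For a $\lambda$-eigenfunction, equality holds in (2). Theorem 8 with $\varphi=1$ and $\delta=1$ therefore gives $\mathcal E(m)\to0$, where $m=\sqrt{1+\Gamma(\psi)}$. Thus $\operatorname{Var}m\to0$. Since $\|m\|$ is bounded, $E|\Gamma(\psi)-\lambda|\to0$.

All bounded multiples of $\psi$ are therefore flat. Apply Lemma 10, with $\langle\psi,P_t\psi\rangle=e^{-\lambda t}$. ∎

### Proof of Theorem 3

Write the spins as $\pm1$. Condition (A1) is clear.

For (A2) we use the main theorem of [BD]. It bounds the inverse log-Sobolev constant of a ferromagnetic Ising model, uniformly in the external field, in terms of the norm of the interaction and the zero-field susceptibility. Boundary conditions act as external fields. By Griffiths' inequality, the susceptibility of a subgraph is at most that of the torus. For $J<J_c(d)$, the latter is bounded in $N$, by sharpness of the phase transition and Simon's inequality (see [DT]). So (A2) holds uniformly in $N$.

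The lower bound now follows from Theorem 1 and the formula $\Lambda_\rho(\frac12,\frac12)=\frac12-\frac1{2\pi}\arccos\rho$.

*An increasing optimizer.* We use the standard fact that the gap has an increasing eigenfunction (compare [N]). Increasing functions span all functions, so some increasing $F$ has nonzero projection on the $\lambda$-eigenspace. This projection equals $\lim_{u\to\infty}e^{\lambda u}P_u(F-EF)$. It is increasing, because the dynamics preserves increasing functions.

The sum of its translates is increasing and nonconstant. Normalize this sum to get $\psi$. Its influences are all equal, and hence at most $C/|V|$. The proof of Theorem 2 shows that $1\{\psi>0\}$ attains the bound.

*The stability of majority.* Now let $M=\sum_ix_i$ and $\psi=M/\|M\|$. By Griffiths' inequality and (1), $|V|\le\|M\|^2\le C|V|$. The functions $LM$ and $L^2M$ have mean zero and bounded differences. So (1) gives
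$$\|L\psi\|+\|L^2\psi\|\le C. \tag{21}$$

Let $g$ be a fixed linear combination of $P_u\psi$ and $P_{u+t}\psi$. In this paragraph, constants may depend on $u$, $t$ and the coefficients. By Lemma 4(c), we can write $g=|V|^{-1/2}\sum_ig_i$ with $\|D_\alpha g_i\|_\infty\le\zeta(d(\alpha,i))$. Here $\zeta$ decays faster than any exponential and does not depend on $N$. It follows that
$$\|D_\alpha D_\beta g_i\|_\infty\le2\sqrt{\zeta(d(\alpha,i))\,\zeta(d(\beta,i))}.$$
Thus $\|D_\alpha g\|_\infty$ and $\sum_\alpha\|D_\alpha D_\beta g\|_\infty$ are both at most $C|V|^{-1/2}$. Hence $|D_\beta\Gamma(g)|\le C/|V|$, and (1) gives $\operatorname{Var}\Gamma(g)\le C/|V|$.

So Lemma 10 applies. Majority changes value between times $0$ and $t$ with probability
$$\tfrac1\pi\arccos\langle\psi,P_t\psi\rangle+o(1). \tag{22}$$

Let $S_i$ be the sum of the spins adjacent to $i$. Then $Lx_i=\tanh(JS_i)-x_i$.

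*The case $d=1$.* Here $\tanh(JS_i)=\frac12\tanh(2J)S_i$, so $-LM=(1-\tanh2J)M$. This eigenvalue is the spectral gap [LP, Theorem 15.5]. By (22), majority attains the bound.

*The case $d\ge2$.* We show that $M$ is uniformly far from being a $\lambda$-eigenfunction. Put
$$Y=(L+\lambda)M=\sum_i\big[(\lambda-1)x_i+\tanh(JS_i)\big].$$
For $N\ge5$, the only site adjacent to all of $K_i=\{i-e_1,\,i+e_1,\,i+e_2\}$ is $i$. With probability bounded below, the other $2d-3$ neighbours of $i$ have spin sum $1$. On that event, the mixed third difference of $Y$ in the three spins of $K_i$ is, up to sign,
$$\tanh4J-2\tanh2J\ne0 .$$

Choose at least $|V|/C$ sites $i$ at mutual distance at least 6, and condition on all spins outside their triples $K_i$. The triples become independent, and $Y$ becomes a sum of functions of single triples. Each configuration of a triple has conditional probability bounded below. So each triple contributes expected conditional variance at least $c>0$. Hence $\operatorname{Var}Y\ge c'|V|$, which gives $\|(L+\lambda)\psi\|^2\ge c''$.

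Let $\nu$ be the spectral measure of $-L-\lambda$ for $\psi$. It is a probability measure on $[0,\infty)$. We have shown $\int s^2d\nu\ge c''$, and (21) gives $\int s^4d\nu\le C$. By the Paley–Zygmund inequality, $\nu([c_1,\infty))\ge c_1$ for some $c_1>0$ independent of $N$. Therefore
$$\langle\psi,P_t\psi\rangle\le e^{-\lambda t}\big(1-c_1(1-e^{-c_1t})\big).$$
Since $\lambda\le C$, this and (22) complete the proof. ∎
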